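# Mechanism Design without Run-time Samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** A designer who fits a mechanism to past data would like to fix it once and then run it on the current bids alone. The known general methods for learning near-optimal all-pay and winner-pays-bid mechanisms do not allow this, and neither do those for turning algorithms into exactly incentive compatible mechanisms. They draw fresh samples at every execution. Hartline and Taggart [2019] left open whether these run-time samples can be removed. We remove them from non-truthful mechanism design in every downward-closed environment, and from black-box reductions for single-parameter agents and for finite type spaces. We also identify two settings where they cannot be removed. Our constructions resemble the A/B test of Chawla, Hartline, and Nekipelov [2016].

## 1. Introduction

Many markets have a payment format that the designer cannot change. In ad exchanges winners pay their bids, and in contests every participant pays with effort. The designer controls the allocation rule, and the data available for tuning it are past equilibrium bids.

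A natural plan is to estimate the value distributions, compute the bids that the optimal mechanism should induce, and allocate as if the agents bid that way. The difficulty is that each agent responds to what the others actually do. A small estimation error moves one agent's bids, which moves the bids of the rest. Even with no error, the resulting game can have other equilibria that perform badly.

Hartline and Taggart [2019] avoid this difficulty by using two kinds of samples. *Design-time* samples are used to choose the mechanism. *Run-time* samples are drawn from the new mechanism's own equilibrium each time it is executed, and each bid is ranked against them. Run-time samples also underlie the black-box reductions that convert an algorithm into an exactly Bayesian incentive compatible (BIC) mechanism. Hartline and Taggart state that an exact reduction from design-time samples alone is open, even for single-parameter agents. They add that removing run-time samples from non-truthful design would likely be a breakthrough on that question. This paper addresses both problems.

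Our mechanisms resemble the A/B test of Chawla, Hartline, and Nekipelov [2016], which runs a main mechanism A most of the time and a mechanism B with small probability. Bids are placed before the coin is flipped, so every bid responds to B. When the slope of the combined allocation rule is known, the bidder's first-order condition links bids to values. Chawla et al. know the slope because their bidders are symmetric and their auctions are rank-based.

We obtain a known slope in a different way. We make A a step function of each agent's own bid, so that within a step all of the slope comes from B. The first-order condition then recovers each value exactly, in any equilibrium, and in time to be used in the same auction. Mechanism A compares each agent's *bid* with the other agents' *inferred values*. These do not depend on anyone's strategy, so errors no longer propagate.

**Summary of Results.**

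1. In every downward-closed environment, polynomially many design-time bid samples suffice to choose an all-pay mechanism that uses no run-time samples and is within $\epsilon$ of the optimal welfare or revenue. Its equilibrium is essentially unique. Unlike the revenue result of Hartline and Taggart, ours does not need regular distributions. (Section 3.)

2. The same holds for winner-pays-bid mechanisms. (Appendix A.)

3. There is a polynomial-time, exactly BIC black-box reduction that uses only design-time samples. It applies to multi-parameter agents with finite type spaces and to single-parameter agents with arbitrary bounded distributions, under any feasibility constraint. (Section 4.)

4. Downward closure cannot be dropped from (1). For a public good, every all-pay mechanism with an upper semicontinuous allocation rule and no run-time samples has an equilibrium with revenue at most $1$. The optimal revenue is $\Omega(\sqrt n)$. (Section 5.1.)

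5. With two additive bidders and two items, no finite number of design-time samples suffices to learn an exactly BIC auction with near-optimal revenue. (Section 5.2.)

**Scope of the Results.** Our non-truthful mechanisms read values from small differences in bids, so they rely on precise best responses. The all-pay allocation rule is monotone in each agent's bid, but the winner-pays-bid rule is not. In our reductions expected payments are nonnegative, though realized payments can be negative.

Result (4) concerns all-pay revenue in the worst equilibrium. Outside downward-closed environments we leave open the welfare objective, the winner-pays-bid format, and the best equilibrium. We also leave open black-box welfare reductions for continuous multi-dimensional types.

**Related Work.** The closest work is Hartline and Taggart [2019], whose mechanisms have a unique equilibrium and allow general feasibility constraints. Their inference step uses the estimator of Chawla et al. [2016].

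Eliciting types with a low-probability lottery, and using them to discipline other reports, goes back to Abreu and Matsushima [1992]. The additional constraint here is that an agent sends one number, and that number fixes the payment. Appendix A also asks one agent about the behavior of the others, in the tradition of Caillaud and Robert [2005].

Black-box reductions were developed by Hartline and Lucier [2015], Hartline, Kleinberg, and Malekian [2011], and Bei and Huang [2011]. From this work we take surrogate matching and the device of mixing in a strictly monotone rule. Dughmi et al. [2017] and Cai et al. [2021] obtain exact BIC from run-time samples through Bernoulli factories. The new ingredient in Section 4 is that the error in each incentive constraint scales with the distance between the two types involved.

Gonczarowski and Weinberg [2021] learn approximately BIC multi-item auctions and ask whether polynomially many samples can make them exact. Brustle, Cai, and Daskalakis [2020] remark on the fragility of exact BIC. Result (5) gives a negative answer for design-time samples and makes no claim about run-time samples. Its first step, that robustness to beliefs forces an ex post envelope condition, follows ideas of Lopomo, Rigotti, and Shannon [2021] and Jehiel, Meyer-ter-Vehn, and Moldovanu [2012].

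Result (4) uses a potential function [Monderer and Shapley 1996]. Segal [2003] and Winter [2004] study similar costs of excluding bad equilibria under complete information.

## 2. Preliminaries

There are $n\ge2$ agents with independent values $v_i\in(0,1]$, drawn from arbitrary distributions $F_i$. The agents know the distributions and the designer does not. An environment is a set $\mathcal X\subseteq\{0,1\}^n$ of feasible allocations. It is *downward closed* if every subset of a feasible set is feasible. In that case we discard agents who can never be served, so every singleton is feasible.

**Payment formats.** A mechanism maps nonnegative bids to a random feasible allocation. In the *all-pay* format every agent pays her bid. In the *winner-pays-bid* format only served agents do. Utility is value received minus payment.

**Bayes-Nash equilibrium.** In a Bayes-Nash equilibrium (BNE), possibly mixed, almost every type of every agent plays only best responses. A direct mechanism is BIC if truthful reporting is a best response for every type. It is individually rational (IR) if every type has nonnegative expected utility, and *ex post* IR if realized utilities are nonnegative. We write OPT for the optimal expected welfare or revenue of a BIC and IR mechanism.

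**Fact 2.1** (Myerson [1981]; see Hartline [2013]). *A nondecreasing interim allocation rule $x$ is BIC with expected payments $vx(v)-\int_0^v x$. The optimal revenue is attained by a deterministic rule that is monotone in each agent's value and charges each winner her threshold value.*

**Fact 2.2** (Milgrom and Weber [1985]). *A Bayesian game with finitely many players and actions, independent types, and bounded measurable payoffs has a mixed BNE.*

**Samples.** A design procedure maps i.i.d. sample profiles to a mechanism. The mechanism is announced, and afterwards it sees only the current bids and its own coins. All guarantees must hold for this fixed mechanism, with probability at least $1-\xi$ over the samples. Throughout, $\epsilon,\xi\in(0,1)$.

**Inference.** Let $\tilde x(b)$ be an agent's probability of service when she bids $b$. The first-order conditions used by Chawla et al. [2016], written in bid space, are
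$$v=\frac1{\tilde x'(b)}\quad\text{(all-pay)},\qquad v=b+\frac{\tilde x(b)}{\tilde x'(b)}\quad\text{(winner-pays-bid)}.\tag{1}$$
Our designer will not know $\tilde x$, but will know the right-hand sides of (1).

## 3. Inference and design for all-pay mechanisms

In this section the environment is downward closed. Section 3.1 defines a family of mechanisms, and Section 3.2 shows that every member reveals values. Sections 3.3 and 3.4 choose a member from samples and bound its performance.

### 3.1 Staircase mechanisms

Fix an integer $k\ge2$ and set
$$\delta=\frac1k,\qquad \eta=\frac{\delta^2}2,\qquad \gamma=\frac{\delta}{n(k+2)},\qquad \zeta=\frac{\eta\gamma}4 .$$
A mechanism has three further parameters.

- *Offsets* $e_i\in\{0,\delta,\dots,1-\delta\}$. They define cutoffs $a_{i\ell}=(\ell+e_i)\delta$ for $\ell=1,\dots,k$.
- A *rule* $y:\{0,\dots,k\}^n\to\mathcal X$, with $y_i$ nondecreasing in coordinate $i$.
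- Nondecreasing *forecasts* $\hat Y_i:\{0,\dots,k\}\to[0,1]$.

The *grade* of a value $v$ is $c_i(v)=|\{\ell:a_{i\ell}-\eta\le v\}|$. The value is *borderline* if it lies in $[a_{i\ell}-\eta,a_{i\ell}+\eta)$ for some $\ell$. Write $\Delta f(\ell)=f(\ell)-f(\ell-1)$ and define
$$\hat X_i(\ell)=(1-\delta)\hat Y_i(\ell)+\gamma(\ell+1),\qquad P_i(\ell)=\sum_{j=1}^{\ell}a_{ij}\,\Delta\hat X_i(j).$$
Then $\hat X_i\le1$, $\Delta\hat X_i\ge\gamma$, and $\Delta P_i\ge\gamma\delta$.

The forecast utility $\hat U_i(\ell)=v\hat X_i(\ell)-P_i(\ell)$ has increments $(v-a_{i\ell})\Delta\hat X_i(\ell)$. Hence
$$\begin{aligned}\Delta\hat U_i(\ell)&<-4\zeta&&\text{if }\ell>c_i(v),\\ \Delta\hat U_i(\ell)&\ge4\zeta&&\text{if }1\le\ell\le c_i(v)\text{ and }v\text{ is not borderline.}\end{aligned}\tag{2}$$

**Definition 3.1.** The *staircase mechanism* assigns to bid $b_i$ a *step* $\ell_i$ and an *inferred value* $s_i$:
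$$\ell_i=\max\{\ell:P_i(\ell)\le b_i\},\qquad s_i=\min\left\{1,\sqrt{\frac{2(b_i-P_i(\ell_i))}{\gamma\delta}}\right\}.$$
Let $c_i=c_i(s_i)$, and say that agent $i$ *overbids* if $\ell_i>c_i$. All agents pay their bids, and one of two branches is run.

- **A** (probability $1-\delta$). Serve agent $i$ if $y_i(\ell_i,c_{-i})=1$ and no *other* agent overbids.
- **B** (probability $\delta$). Pick an agent $i$ uniformly. Serve her alone with probability $(\ell_i+1+\delta s_i)/(k+2)$.

Branch A is feasible. If nobody overbids, monotonicity implies that it serves a subset of $y(c)$. If exactly one agent overbids, it serves at most that agent. Otherwise it serves nobody.

An overbidding agent is not penalized herself. This keeps her allocation in A independent of her own inferred value.

### 3.2 Inference equation

**Lemma 3.2.** *Every staircase mechanism has a BNE. In every BNE, $s_i=v_i$ almost surely for all $i$.*

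*Proof.* Fix the other agents' strategies and define
$$z_i(\ell)=(1-\delta)\,y_i(\ell,c_{-i})\,\mathbf 1\{\text{no other agent overbids}\}+\gamma(\ell+1),\qquad Z_i(\ell)=\mathbf E[z_i(\ell)].$$
For $s\in[0,1]$, the bid $P_i(\ell)+\gamma\delta s^2/2$ lies on step $\ell$, because $\Delta P_i\ge\gamma\delta$. Its utility is
$$v_iZ_i(\ell)-P_i(\ell)+\gamma\delta\,(v_is-s^2/2).\tag{3}$$
Any other bid on this step costs more than the bid with $s=1$ and receives the same allocation. So the unique best bid on each step has $s=v_i$. This is condition (1).

It remains for each agent to choose a step. That game has a BNE by Fact 2.2, and this BNE is also an equilibrium of the full game. ∎

Equilibrium bids from any staircase mechanism are therefore as informative as values. A designer with no data can begin with $y\equiv0$.

### 3.3 Choosing the parameters

Let $w_{i0}=0$ and $w_{i\ell}=a_{i\ell}-\eta$ for $\ell\ge1$. A value of grade $\ell$ lies in $[w_{i\ell},w_{i\ell}+2\delta]$. For welfare and revenue respectively, define the score of rule $y$ at grade profile $c$ by
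$$J_y(c)=\sum_i w_{ic_i}\,y_i(c),\qquad J_y(c)=\sum_i\sum_{\ell=1}^{c_i}w_{i\ell}\,\big(y_i(\ell,c_{-i})-y_i(\ell-1,c_{-i})\big).$$
On grades that can occur, both scores lie in $[0,n]$. Let $G$ be the true distribution of the grade profile, and let $Y_i(\ell)=\mathbf E_G[y_i(\ell,c_{-i})]$.

The design procedure takes three batches of $N=\lceil\zeta^{-2}\ln(8n(k+1)/\xi)\rceil$ bid profiles and converts them to values by Lemma 3.2.

1. Choose each $e_i$ so that at most a $\delta$ fraction of agent $i$'s values in the first batch are borderline. This is possible because the $k$ offsets have disjoint borderline sets.
2. Let $\hat G$ be the product of the empirical grade distributions in the second batch. Choose a rule $y$ that maximizes $\mathbf E_{\hat G}[J_y]$.
3. Let $\hat Y_i(\ell)$ be the average of $y_i(\ell,c_{-i})$ over the third batch.

Call the parameters *accurate* if each agent is borderline with probability at most $2\delta$, $|\hat Y_i-Y_i|\le\zeta$ everywhere, and $\mathbf E_G[J_y]\ge\mathrm{OPT}-4n\delta$. The following lemma is proved in Appendix B.

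**Lemma 3.3.** *The parameters are accurate with probability at least $1-3\xi/4$.*

### 3.4 Equilibrium and performance bounds

**Lemma 3.4.** *With accurate parameters, almost surely no agent overbids in any BNE, and every agent who is not borderline chooses step $c_i(v_i)$. The BNE is unique up to null sets and the choices of finitely many indifferent types.*

*Proof.* By Lemma 3.2, the grades computed by the mechanism have distribution $G$ in every BNE. Since $y_i$ is monotone, the indicator in $z_i$ can only reduce the increments of $Z_i$. So, whichever steps the other agents choose,
$$\Delta Z_i(\ell)\le(1-\delta)\Delta Y_i(\ell)+\gamma\le\Delta\hat X_i(\ell)+2\zeta .$$
By (3), moving from step $\ell-1$ to step $\ell$ gains at most $\Delta\hat U_i(\ell)+2\zeta$. By (2), this is negative when $\ell>c_i(v_i)$. Thus nobody overbids.

The indicator is therefore $1$ almost surely, and $Z_i(\ell)=(1-\delta)Y_i(\ell)+\gamma(\ell+1)$. The same move now gains at least $\Delta\hat U_i(\ell)-2\zeta$. This is positive when $\ell\le c_i(v_i)$ and $v_i$ is not borderline.

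Finally, $Z_i$ is strictly increasing and is the same in every BNE. Each pair of steps is therefore tied for at most one value. ∎

**Theorem 3.5.** *Consider any downward-closed environment, with welfare or revenue as the objective. Take*
$$O\!\left(n^{10}\epsilon^{-8}\log\frac n{\epsilon\xi}\right)$$
*bid profiles from any BNE of any staircase mechanism. The design procedure with $k=\lceil11n/\epsilon\rceil$ returns an all-pay mechanism that uses no run-time samples. With probability at least $1-\xi$, its BNE is unique in the sense of Lemma 3.4, and every BNE obtains at least $\mathrm{OPT}-\epsilon$.*

*Proof.* The sample bound follows from $\zeta^{-2}=O(n^2k^8)$. Suppose the parameters are accurate. Let $m_i(c)\in[0,1]$ be the expectation of agent $i$'s term in $J_y$, given that her grade is $c$. It equals $w_{ic}Y_i(c)$ for welfare and $\sum_{\ell=1}^c w_{i\ell}\Delta Y_i(\ell)$ for revenue.

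An agent of grade $c$ who is not borderline chooses step $c$. For welfare, she contributes at least $(1-\delta)m_i(c)$. For revenue, she pays at least
$$P_i(c)\ge(1-\delta)\sum_{\ell=1}^{c}w_{i\ell}\,\Delta\hat Y_i(\ell)\ge(1-\delta)m_i(c)-2k\zeta .$$
In both cases she contributes at least $m_i(c)-2\delta$. Borderline values have probability at most $2\delta$ and contribute a nonnegative amount. The objective is therefore at least
$$\mathbf E_G[J_y]-4n\delta\ge\mathrm{OPT}-8n\delta.\qquad∎$$

## 4. Applications to black-box reductions

Branch B also supplied the margin in (2) that absorbed the estimation error. We now use this role of B to obtain exact incentive compatibility.

We are given a possibly randomized algorithm $\mathcal A$. The only outcomes known to be feasible are those that $\mathcal A$ returns. Downward closure is not assumed.

### 4.1 Finite type spaces

Agent $i$ has a type in a known finite set $T_i$, drawn independently from an unknown distribution $D_i$. Her value $v_i(t,o)\in[0,1]$ for outcome $o$ can be evaluated exactly. Add to each $T_i$ a *null type*, of probability zero, that values every outcome at $0$. Let $T=\max_i|T_i|$.

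**Theorem 4.1.** *Using $\mathrm{poly}(n,T,1/\epsilon,\log(1/\xi))$ design-time samples and calls to $\mathcal A$, one can construct in polynomial time a mechanism that uses no run-time samples. With probability at least $1-\xi$, it is exactly BIC and ex post IR, every type has nonnegative expected payment, and its welfare is at least that of $\mathcal A$ minus $\epsilon$.*

Two types may be arbitrarily close, so B cannot give them a fixed margin. We instead make both the margin and the error proportional to their distance.

In this section set $\delta=\epsilon/(3n)$ and $\zeta=\delta/(4nT^2)$. Let $N$ be a sufficiently large multiple of $n^2T^2\zeta^{-2}\log(nT/\xi)$. For each triple $(i,t,t')$ with $t\ne t'$, let $f_{itt'}(o)=v_i(t,o)-v_i(t',o)$. The design has four steps.

1. Let $\hat D$ be the product of the empirical type distributions from $N$ samples.
2. Run $\mathcal A$ on $N$ draws from $\hat D$, and let $\Omega$ be the set of outcomes. Let $I_{itt'}$ be the smallest interval containing $f_{itt'}(\Omega)$, and let $d_{itt'}$ be its length. Call $o$ *typical* if $f_{itt'}(o)\in I_{itt'}$ for all triples. Let $\mathcal A'$ run $\mathcal A$ and replace any atypical outcome by a fixed member of $\Omega$.
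3. For $s$ in the support of $\hat D_i$, let $V_i(t,s)$ be the expectation of $v_i(t,\mathcal A'(s,s_{-i}))$ over $s_{-i}\sim\hat D_{-i}$. Estimate it by $\hat V_i(t,s)$ from $N$ runs, using the same runs for every $t$.
4. Find a coupling of $\hat D_i$ with itself that maximizes the expectation of $\hat V_i(t,s)$. Let $\alpha_i(s)$ be optimal dual prices, and let $u_i(t)=\max_s\{\hat V_i(t,s)-\alpha_i(s)\}$. Shift $\alpha_i$ by a constant so that $u_i$ vanishes at the null type. Then $u_i\ge0$.

The *surrogate* of type $t$ is drawn from the coupling conditioned on $t$. By complementary slackness it attains the maximum that defines $u_i(t)$. If $\hat D_i(t)=0$, the surrogate is any maximizer.

**Definition 4.2.** On reports $t_1,\dots,t_n$, the mechanism runs one of two branches.

- **A** (probability $1-\delta$). Run $\mathcal A'$ on independently drawn surrogates to obtain $o$. Charge agent $i$ the amount $v_i(t_i,o)-u_i(t_i)$.
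- **B** (probability $\delta$). Pick a triple $(i,t,t')$ uniformly. Let $o^+$ and $o^-$ maximize and minimize $f_{itt'}$ over $\Omega$, and let $g(\cdot)=v_i(\cdot,o^+)-v_i(\cdot,o^-)$. Price the two outcomes so that the cheaper is free and the price of $o^+$ minus that of $o^-$ is $(g(t)+g(t'))/2$. Implement the one that agent $i$'s report prefers, and charge only her.

*Proof of Theorem 4.1.* With probability at least $1-\xi$, the following all hold:

- (a) $D$ and $\hat D$ are within $\zeta$ in total variation.
- (b) On $\hat D$, algorithm $\mathcal A$ returns an atypical outcome with probability at most $\delta$.
- (c) For all triples and all $s$, the difference $\hat V_i(t,s)-\hat V_i(t',s)$ is within $\zeta d_{itt'}$ of $V_i(t,s)-V_i(t',s)$.

Claims (a) and (c) follow from Hoeffding's inequality and a union bound. For (c), the averaged quantity lies in an interval of length $d_{itt'}$. For (b), the mass above the sample maximum of $f_{itt'}$ exceeds $\delta/(nT^2)$ with probability at most $(1-\delta/(nT^2))^N$. Minima are covered by exchanging $t$ and $t'$.

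*Incentives.* Suppose type $t$ of agent $i$ reports $t'$, and write $d=d_{itt'}$. Condition on branch A and on her surrogate $s$. Relative to her truthful utility $u_i(t)$, she gains
$$\mathbf E[f_{itt'}(o)\mid s]+u_i(t')-u_i(t).$$
Since $s$ attains the maximum for $t'$, we have $u_i(t)-u_i(t')\ge\hat V_i(t,s)-\hat V_i(t',s)$. By (a), the other agents' surrogates have a joint distribution within $\zeta$ of $\hat D_{-i}$. Also, $f_{itt'}(o)$ always lies in $I_{itt'}$. Together with (c), these facts bound the gain by $2\zeta d$.

In branch B a misreport never helps. The triple $(i,t,t')$ is used with probability at least $\delta/(nT^2)=4\zeta$, and then the misreport loses $d/2$. The total gain is at most $2\zeta d-4\zeta\cdot d/2=0$. So the mechanism is exactly BIC.

*Payments.* A truthful agent has utility $u_i(t)\ge0$ in A. In B she either pays nothing or has a free option. So the mechanism is ex post IR. The null type has utility $0$, so its incentive constraints say that every report has nonnegative expected payment.

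*Welfare.* Taking $t'$ null in (c) gives $|\hat V_i-V_i|\le\zeta$. The identity coupling is feasible in step 4. So on $\hat D$, branch A has at least the welfare of $\mathcal A'$ minus $2n\zeta$. Replacing $\mathcal A'$ by $\mathcal A$ costs at most $n\delta$, by (b). Passing from $\hat D$ to $D$ on both sides costs at most $2n\zeta$. Branch B costs at most $n\delta$. The total is at most $3n\delta=\epsilon$. ∎

### 4.2 Single-parameter agents

**Corollary 4.3.** *The conclusions of Theorem 4.1 hold for single-parameter agents with arbitrary independent values in $(0,1]$ and any feasibility constraint, using $\mathrm{poly}(n,1/\epsilon,\log(1/\xi))$ samples and calls.*

*Proof.* Round values down to multiples of $1/k$, where $k=\lceil4n/\epsilon\rceil$. Store $M$ design-time samples for each agent. Define an algorithm $\mathcal A^\circ$ on rounded values as follows. It replaces each rounded value by a uniformly random stored sample with that rounding, or by any stored sample if there is none. It then runs $\mathcal A$.

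The welfare of $\mathcal A$ on the product of the stored empirical distributions is an unbiased estimate of its true welfare. Changing one of the $nM$ samples changes this estimate by at most $n/M$. For polynomial $M$, McDiarmid's and Hoeffding's inequalities give two guarantees with probability at least $1-\xi/2$. The estimate is within $\epsilon/4$, and the rounded empirical product distribution is within $\epsilon/(4n)$ of the true one in total variation. Rounding costs at most $n/k$, so $\mathcal A^\circ$ loses at most $3\epsilon/4$ relative to $\mathcal A$.

Apply Theorem 4.1 to $\mathcal A^\circ$ with new samples, loss $\epsilon/4$, and failure probability $\xi/2$. The result is BIC for all rounded types, so its interim allocation rules are nondecreasing.

Keep this allocation rule and replace the payments. Suppose agent $i$'s rounded value is $\ell/k$, and let $\chi_\ell$ indicate whether she is served. For each $j<\ell$, rerun the allocation rule with her report changed to $j/k$ and the others' actual reports. Let $\chi_j$ indicate whether she is served in that run. Charge her
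$$\frac1k\Big(\ell\chi_\ell-\sum_{j<\ell}\chi_j\Big).$$
The expectation of this charge is exactly the payment in Fact 2.1, which is nonnegative. The charge never exceeds her realized value, and computing it needs no samples. ∎

## 5. Limits of design-time samples

### 5.1 Public goods

Let $\mathcal X=\{(0,\dots,0),(1,\dots,1)\}$, with values uniform on $(0,1]$. With run-time samples, Hartline and Taggart [2019] obtain near-optimal all-pay revenue here in a unique equilibrium. Without them, an all-pay mechanism is a measurable function $x(b)$ giving the probability that the good is provided. The next theorem holds even if the designer knows the distribution.

**Theorem 5.1.** *The optimal revenue is at least $\sqrt n/6$. If $x$ is upper semicontinuous, the all-pay mechanism has a BNE with revenue at most $1$. For arbitrary $x$ and any $\alpha>0$, there is a strategy profile with revenue at most $1$ from which no agent can gain more than $\alpha$ ex ante.*

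*Proof.* Let $S=\sum_i(2v_i-1)$ be the sum of virtual values. Providing the good when $S\ge0$ earns $\mathbf E|S|/2$ [Myerson 1981]. We have $\mathbf E[S^2]=n/3$ and $\mathbf E[S^4]\le3(n/3)^2$. Hölder's inequality then gives $\mathbf E|S|\ge\sqrt n/3$.

For a pure strategy profile, define
$$\Phi=\mathbf E\big[x(b_1(v_1),\dots,b_n(v_n))\big]-\sum_i\mathbf E\big[b_i(v_i)/v_i\big].$$
The all-zero profile has $\Phi\ge0$. Since $v_i\le1$, every profile with $\Phi\ge0$ has revenue at most $1$.

Suppose one agent deviates and her type $v$ gains $h(v)$. We may assume $h\ge0$, by letting the other types keep their bids. Then $\Phi$ rises by $\mathbf E[h(v)/v]\ge\mathbf E[h(v)]$. Any profile with $\Phi\ge\max\{0,\sup\Phi-\alpha\}$ therefore proves the last claim.

Now let $x$ be upper semicontinuous, and take a maximizing sequence for $\Phi$. Replacing bids above $1$ by $0$ does not lower $\Phi$. Neither does rearranging each strategy to be nondecreasing, which preserves the bid distributions. By Helly's theorem a subsequence converges pointwise, and by Fatou's lemma the limit maximizes $\Phi$.

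At this limit the interim allocation rules are upper semicontinuous. So every type has a least best response, which is monotone in the type and hence measurable. Switching to it cannot raise $\Phi$, so almost every type is already best responding. ∎

### 5.2 Multi-item auctions

Consider two additive bidders and two items. For $\theta\in[0.1,0.101]$, define a product distribution $D_\theta$ as follows.

- Bidder 1's values $(t_1,t_2)$ are uniform on $[0,1]\times[0,0.1]$.
- Bidder 2 values item 2 at $0$. She values item 1 at $0$ with probability $\theta$, and at $1$ otherwise.

Let $M_\theta$ be the following auction. It offers item 1 to bidder 2 at price $1$. For a price of $0.08$, it offers bidder 1 item 2 together with item 1 if that item is unsold. Bidder 1 accepts when $\theta t_1+t_2\ge0.08$, which has probability at least $0.68$. Thus $M_\theta$ is BIC and IR, and
$$\mathrm{OPT}(D_\theta)\ge1-\theta+0.0544.\tag{4}$$

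The next lemma, proved in Appendix B, shows that the gain from bundling is lost once a mechanism is BIC for two values of $\theta$.

**Lemma 5.2.** *If a mechanism is BIC and IR for $D_\theta$, and also BIC for $D_{\theta'}$ with $\theta'\ne\theta$, then its revenue on $D_\theta$ is less than $1-\theta+0.053$.*

**Theorem 5.3.** *Fix any $N$ and any randomized procedure that maps $N$ design-time samples to a direct mechanism. For all but countably many $\theta$, there is probability zero that the output on samples from $D_\theta$ is BIC and IR for $D_\theta$ with revenue at least $\mathrm{OPT}(D_\theta)-0.001$.*

*Proof.* Let $E_\theta$ be the set of samples and coins for which the output is BIC and IR for $D_\theta$ and earns at least $1-\theta+0.053$. By Lemma 5.2 these sets are pairwise disjoint. So only countably many have positive probability when the samples come from $D_{0.1}$.

The distributions $D_\theta^N$ have the same null sets for all $\theta$. Hence every other $E_\theta$ also has probability zero under $D_\theta$. The theorem follows from (4). ∎

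The auction $M_{0.1}$ earns $1-\theta+0.0544$ on $D_\theta$ and violates incentive constraints by at most $\theta-0.1$. So the same proof shows that design-time samples cannot repair an arbitrarily small violation of BIC at vanishing cost in revenue.

## References

Abreu, D. and Matsushima, H. 1992. Virtual implementation in iteratively undominated strategies: Complete information. *Econometrica* 60.

Bei, X. and Huang, Z. 2011. Bayesian incentive compatibility via fractional assignments. In *SODA*.

Brustle, J., Cai, Y., and Daskalakis, C. 2020. Multi-item mechanisms without item-independence: Learnability via robustness. In *EC*.

Cai, Y., Oikonomou, A., Velegkas, G., and Zhao, M. 2021. An efficient ε-BIC to BIC transformation and its application to black-box reduction in revenue maximization. In *SODA*.

Caillaud, B. and Robert, J. 2005. Implementation of the revenue-maximizing auction by an ignorant seller. *Review of Economic Design* 9.

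Chawla, S., Hartline, J., and Nekipelov, D. 2016. A/B testing of auctions. In *EC*.

Dughmi, S., Hartline, J., Kleinberg, R., and Niazadeh, R. 2017. Bernoulli factories and black-box reductions in mechanism design. In *STOC*.

Gonczarowski, Y. and Nisan, N. 2017. Efficient empirical revenue maximization in single-parameter auction environments. In *STOC*.

Gonczarowski, Y. and Weinberg, S. M. 2021. The sample complexity of up-to-ε multi-dimensional revenue maximization. *Journal of the ACM* 68.

Hartline, J. 2013. Bayesian mechanism design. *Foundations and Trends in Theoretical Computer Science* 8.

Hartline, J., Kleinberg, R., and Malekian, A. 2011. Bayesian incentive compatibility via matchings. In *SODA*.

Hartline, J. and Lucier, B. 2015. Non-optimal mechanism design. *American Economic Review* 105.

Hartline, J. and Taggart, S. 2019. Sample complexity for non-truthful mechanisms. In *EC*. arXiv:1608.01875.

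Jehiel, P., Meyer-ter-Vehn, M., and Moldovanu, B. 2012. Locally robust implementation and its limits. *Journal of Economic Theory* 147.

Lopomo, G., Rigotti, L., and Shannon, C. 2021. Uncertainty in mechanism design. Working paper.

Milgrom, P. and Weber, R. 1985. Distributional strategies for games with incomplete information. *Mathematics of Operations Research* 10.

Monderer, D. and Shapley, L. 1996. Potential games. *Games and Economic Behavior* 14.

Myerson, R. 1981. Optimal auction design. *Mathematics of Operations Research* 6.

Segal, I. 2003. Coordination and discrimination in contracting with externalities: Divide and conquer? *Journal of Economic Theory* 113.

Winter, E. 2004. Incentives and discrimination. *American Economic Review* 94.

## Appendix A. Inference and design for winner-pays-bid mechanisms

We return to the notation of Section 3. Two changes are needed.

First, condition (1) now involves $\tilde x/\tilde x'$. We therefore make the allocation depend multiplicatively on the position of the bid within a step.

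Second, payments are no longer sunk, so overbidding by others may encourage an agent to overbid. To exclude such equilibria, agent 1's bid also selects an *alarm level*, which is rewarded by a quadratic scoring rule.

The mechanism has one more parameter, $\sigma\in(0,1]$. Set
$$\omega=\frac{\delta\zeta}{5n},\qquad\rho=\sigma\omega^6,\qquad\kappa=\frac\rho{1-\rho},$$
and note that $1/\omega$ is an integer. An *option* is a pair $(\ell,\varphi)$ of a step and an alarm level. For agent 1, $\varphi\in\{0,\omega,2\omega,\dots,1\}$. For the other agents, $\varphi=0$. The *base bid* of an option is
$$\beta_i(\ell,\varphi)=\frac{P_i(\ell)}{\hat X_i(\ell)}+\frac{\rho\varphi}\omega.$$
We have $\beta_i(0,0)=0$, and $\beta_i(\ell,0)\le a_{i\ell}$ for $\ell\ge1$. Hence
$$\beta_i(\ell,0)-\beta_i(\ell-1,0)=\frac{\Delta\hat X_i(\ell)\,\big(a_{i\ell}-\beta_i(\ell-1,0)\big)}{\hat X_i(\ell)}\ge\gamma\delta .$$
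It follows that the intervals $(\beta,\beta+\rho]$ of distinct options are disjoint.

**Definition A.1.** A bid $\beta_i(\ell,\varphi)+\rho\tau$ with $\tau\in(0,1]$ selects option $(\ell,\varphi)$ and has inferred value $s_i=\beta_i(\ell,\varphi)+\tau$. Any other bid is read as $\ell=\varphi=\tau=s_i=0$. Grades and overbidding are as in Definition 3.1. Let $O$ indicate that some agent other than 1 overbids.

- With probability $1-\delta$, allocate as in Definition 3.1 with the term $\delta s_i$ omitted. Then, with probability $\varphi_1$, drop every agent other than 1.
- With probability $\delta$, pick an agent $i$ uniformly and serve at most her. If $i\ne1$, serve her with probability $\hat X_i(\ell_i)$. If $i=1$, serve her with probability $\omega(1+2\varphi_1O-\omega\varphi_1^2)/3$.

Finally, retain each served agent $i$ with probability $\tau_i^\kappa$. Retained agents pay their bids.

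**Lemma A.2.** *Every such mechanism has a BNE, and $s_i=v_i$ almost surely in every BNE.*

*Proof.* Given the other agents' strategies, agent $i$ is served with probability $Q_i(\ell,\varphi)\tau^\kappa$, where $Q_i>0$ does not depend on $\tau$. Option $(0,0)$ offers positive utility, so she only chooses options with $r=v_i-\beta>0$. For such an option, $(r-\rho\tau)\tau^\kappa$ is uniquely maximized at $\tau=r$. This gives $s_i=v_i$. Existence follows from Fact 2.2, as in Lemma 3.2. ∎

The best utility from an option is thus $\psi(v_i-\beta)\,Q_i$, where $\psi(r)=(1-\rho)r_+^{1+\kappa}$ and $r_+=\max\{r,0\}$. For $r\le1$, the function $\psi$ is 1-Lipschitz and lies within $2\rho$ of $r_+$.

**Lemma A.3.** *Suppose that, for some $\lambda\ge\delta/n$, all of agent $i$'s options satisfy*
$$|Q_i(\ell,\varphi)-\lambda\hat X_i(\ell)|\le\lambda\zeta+3\omega.$$
*Then she does not overbid, and she chooses step $c_i(v_i)$ unless she is borderline.*

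*Proof.* Since $2\rho+\rho/\omega\le\omega$, the utility of option $(\ell,\varphi)$ differs from $\lambda\hat U_i(\ell)_+$ by at most $\lambda\zeta+4\omega<2\lambda\zeta$. A chosen option has $\beta<v_i$, so $\hat U_i(\ell)>0$. If its step violated either claim, then by (2) an adjacent step would raise $\lambda\hat U_i$ by at least $4\lambda\zeta$. That step would be strictly better. ∎

**Theorem A.4.** *Theorem 3.5 holds with the winner-pays-bid mechanisms of Definition A.1 in place of staircase mechanisms.*

*Proof.* Run the design procedure of Section 3.3, using Lemma A.2 for inference. Let $\sigma$ be agent 1's smallest sampled value. Then $\Pr[v_1<\sigma]\le\omega$, except with probability at most $(1-\omega)^N\le\xi/4$. Assume this bound and that the parameters are accurate. Fix a BNE, and let
$$p=\mathbf E[O],\qquad\varphi^*=\min\{1,p/\omega\}.$$

*The alarm level is close to $\varphi^*$.* The expected score $(1+2\varphi p-\omega\varphi^2)/3$ is maximized over $[0,1]$ at $\varphi^*$. An alarm level at distance at least $\omega$ from $\varphi^*$ loses at least $\omega^3/3$ in score. The nearest available level loses at most $\omega^3/12$. Switching from the former to the latter raises $Q_1$ by at least $\delta\omega^4/(4n)$ and moves the base bid by at most $\rho/\omega$.

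A type $v_1\ge\sigma$ gets at least $\sigma\gamma/4$ from option $(0,0)$. Her chosen option therefore has $\psi(v_1-\beta)\ge\sigma\gamma/4$, and the switch would gain at least
$$\frac{\sigma\gamma\delta\omega^4}{16n}-\sigma\omega^5>0 .$$
So these types choose $\varphi_1$ within $\omega$ of $\varphi^*$, and $\mathbf E|\varphi_1-\varphi^*|\le2\omega$.

*Nobody overbids.* For $i\ne1$,
$$Q_i(\ell,0)=(1-\delta)\,\mathbf E[(1-\varphi_1)z_i(\ell)]+\frac\delta n\hat X_i(\ell).$$
With $\lambda=(1-\delta)(1-\varphi^*)+\delta/n$, this gives
$$|Q_i-\lambda\hat X_i|\le2\omega+(1-\delta)(1-\varphi^*)\,|Z_i-\hat X_i|.\tag{5}$$
For every agent, accuracy gives $|Z_i-\hat X_i|\le\zeta+\Pr[\text{another agent overbids}]$.

Suppose $p\ge\omega$. Then $\varphi^*=1$, and (5) with Lemma A.3 shows that no agent $i\ne1$ overbids. This means $p=0$, a contradiction.

So $p<\omega$, and therefore $|Q_1-(1-\delta)\hat X_1|\le(1-\delta)\zeta+2\omega$. By Lemma A.3, agent 1 does not overbid. The right side of (5) is then at most $\lambda\zeta+3\omega$, so no other agent overbids either. Hence $p=0$.

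*Uniqueness.* When $p=0$, alarm level $0$ has both the highest score and the lowest base bid, so every type chooses it. The functions $Q_i$ are therefore the same in every BNE. Two steps give equal positive utility for at most one value, because $(v-\beta)/(v-\beta')$ is strictly monotone for $v>\max\{\beta,\beta'\}$.

*Performance.* Grade $0$ contributes nothing to $J_y$. An agent of grade $c\ge1$ who is not borderline chooses step $c$ with $\tau\ge\eta$, so $\tau^\kappa\ge1-\delta$. She is served with probability at least $(1-\delta)^2Z_i(c)$, and her expected payment is at least $(1-\delta)^2(P_i(c)-\zeta)$. Relative to the bounds in the proof of Theorem 3.5, this loses at most $3\delta$ per agent. The objective is at least $\mathrm{OPT}-11n\delta\ge\mathrm{OPT}-\epsilon$. ∎

## Appendix B. Deferred proofs

*Proof of Lemma 3.3.* Consider the following empirical averages:

- the borderline frequency of each agent under each offset, in the first batch;
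- the frequency of each grade of each agent, in the second batch;
- each $\hat Y_i(\ell)$, in the third batch.

There are at most $3n(k+1)$ of them. Apply Hoeffding's inequality to each, conditioning on the earlier batches. With probability at least $1-3\xi/4$, all are within $\zeta$ of their means. This gives the first two accuracy conditions.

It also puts $\hat G$ within $n(k+1)\zeta\le\delta$ of $G$ in total variation. So $\mathbf E_G[J_y]$ is within $2n\delta$ of the best expected score of any rule. It remains to find a rule with expected score at least $\mathrm{OPT}-2n\delta$.

For welfare, maximize $\sum_iw_{ic_i}x_i$ over $x\in\mathcal X$, breaking ties in a fixed order. This rule is monotone and loses at most $2\delta$ per agent.

For revenue, we use the randomized rounding idea of Gonczarowski and Nisan [2017]. Let $x^*$ be the optimal rule from Fact 2.1. Independently for each $i$ and $\ell$, draw $t_{i\ell}$ from $F_i$ conditioned on grade $\ell$. If that grade has probability zero, use any value of that grade, or $1$ if there is none. Set $y(c)=x^*(t_{1c_1},\dots,t_{nc_n})$. This rule is monotone.

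When $c\sim G$, the argument of $x^*$ has the true value distribution. If agent $i$ wins and $\ell$ is her lowest winning grade, then her term in $J_y$ is $w_{i\ell}$. Her threshold under $x^*$ is at most $t_{i\ell}\le w_{i\ell}+2\delta$. The expected score is therefore at least $\mathrm{OPT}-2n\delta$, and some draw of the $t_{i\ell}$ attains this bound. ∎

*Proof of Lemma 5.2.* Let $x^L(t)$ and $x^H(t)$ be bidder 1's allocation vectors when bidder 2's value for item 1 is $0$ and $1$, respectively. By BIC, bidder 1's interim utility $u$ under $D_\theta$ is convex and Lipschitz, with
$$\nabla u=\theta x^L+(1-\theta)x^H$$
almost everywhere. The same holds for her utility under $D_{\theta'}$.

Solving these two linear equations gives Lipschitz functions $u^L$ and $u^H$ with $\nabla u^L=x^L$ and $\nabla u^H=x^H$ almost everywhere. Normalize both to vanish at the origin. They are then nondecreasing and nonnegative, and
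$$u=u(0)+\theta u^L+(1-\theta)u^H,$$
where $u(0)\ge0$ by IR.

Let $\Psi(f)=\mathbf E[t\cdot\nabla f(t)-f(t)]$. Bidder 1's expected payment is $\Psi(u)\le\theta\Psi(u^L)+(1-\theta)\Psi(u^H)$.

Integrating $\nabla u^L$ along the first coordinate gives $\mathbf E[u^L]\ge\mathbf E[(1-t_1)x_1^L]$. Therefore
$$\Psi(u^L)\le\mathbf E[(2t_1-1)_+]+\mathbf E[t_2]=0.3 .$$
Integrating $\nabla u^H$ along the second coordinate gives $\mathbf E[u^H]\ge\mathbf E[(0.1-t_2)x_2^H]$. With $z=\mathbf E[x_1^H]$,
$$\Psi(u^H)\le z+\mathbf E[(2t_2-0.1)_+]=z+0.025 .$$

By feasibility and IR, bidder 2's expected payment is at most $(1-\theta)(1-z)$. The total revenue is at most
$$0.3\,\theta+1.025\,(1-\theta)=1-\theta+0.025+0.275\,\theta<1-\theta+0.053,$$
because $\theta\le0.101$. ∎
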